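\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tdeg}{\operatorname{tdeg}}
\DeclareMathOperator*{\avg}{avg}

\title[Equivalence of the Sarnak and Chowla conjectures]{The Equivalence of the Sarnak and Chowla Conjectures, and M\"obius Disjointness for Systems of Finite Topomorphic Degree}
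\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Chowla conjecture, the Sarnak conjecture, and their logarithmically averaged forms in Tao's formulation are all equivalent. In particular, Sarnak's conjecture implies Chowla's. This follows from an unconditional dilation identity: the correlation of the Liouville function $\lambda$ at any single scale $N$ is close, for most primes $r$, to the correlation with shifts multiplied by $r$ at scale $rN$. The proof compresses the predictable part of $\lambda$ by means of an entropy inequality which can be iterated without accumulating errors.

We further show that no Furstenberg system of $\lambda$, defined by ordinary averages, has an irrational eigenvalue. As an application, every minimal system of finite conditional topomorphic degree satisfies Sarnak's conjecture. This covers all minimal systems with finite maximal sequence entropy and answers a question of Huang, Lian, Shao, and Ye.
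\end{abstract}
\maketitle

\section{Introduction}

Minimal mean equicontinuous systems are measure-theoretically isomorphic to their maximal equicontinuous factors, and they are disjoint from the M\"obius function \cite{DG}. Liu \cite{Liu} showed that the finite-multiplicity version of this class is governed by one invariant. For a minimal $\Z$-system $(X,T)$, the \emph{conditional topomorphic degree} is
\[
\tdeg(X):=\sup_{\mu}\operatorname*{ess\,sup}_{\zeta\in X_{\rm eq}}|\operatorname{supp}\mu_\zeta|,
\]
where $\mu$ ranges over the invariant measures and is disintegrated over the maximal equicontinuous factor $X_{\rm eq}$. By \cite[Theorems 1.1 and 1.3]{Liu}, mean $r$-equicontinuity is equivalent to $\tdeg(X)\le r-1$, and the maximal topological sequence entropy satisfies $h^*_{\rm top}(X)\ge\log\tdeg(X)$.

Using a theorem of Frantzikinakis and Host \cite{FH}, Huang, Lian, Shao and Ye proved the logarithmic Sarnak conjecture for minimal systems with $h^*_{\rm top}<\infty$. They asked the following \cite[Question 2]{HLSY}.

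\begin{question}\label{q}
Does every minimal system with finite maximal topological sequence entropy satisfy the Sarnak conjecture?
\end{question}

The difficulty lies in passing from logarithmic to ordinary averages, and it is not particular to these systems. Our main result removes it at the level of the conjectures themselves. Let $\lambda$ be the Liouville function. Following Tao \cite{Tao17}, consider four statements.
\begin{enumerate}[leftmargin=4em]
\item[(C)] For $k\ge1$ and pairwise nonproportional forms $a_in+b_i$ with $a_i\ge1$, $b_i\ge0$, one has $\sum_{n\le N}\prod_{i\le k}\lambda(a_in+b_i)=o(N)$.
\item[(S)] For every system $(X,T)$ of zero topological entropy, $f\in C(X)$ and $x\in X$, one has $\sum_{n\le N}\lambda(n)f(T^nx)=o(N)$.
\item[(C$_{\log}$)] The sums in (C), with weight $1/n$ and range $N/w\le n\le N$, are $o(\log w)$ whenever $2\le w\le N$ and $w\to\infty$.
\item[(S$_{\log}$)] The same holds for the sums in (S).
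\end{enumerate}
It is known that (C)$\Rightarrow$(S)$\Rightarrow$(S$_{\log}$)$\Leftrightarrow$(C$_{\log}$); see \cite{Tao17}. In the converse direction, (S) was known to imply (C) only along a subsequence of scales \cite{GKL}.

\begin{theorem}\label{thm:equiv}
The statements \textup{(C)}, \textup{(S)}, \textup{(C$_{\log}$)} and \textup{(S$_{\log}$)} are equivalent.
\end{theorem}

We do not prove any of the four conjectures. Theorem~\ref{thm:equiv} is deduced from an unconditional identity. For $m\ge1$, $h_0\in\Z$ and distinct $h_1,\dots,h_k\in\Z$, put
\[
c_N(d):=\avg_{n\le dN}\ \one_{m\mid n+h_0d}\prod_{i=1}^k\lambda(n+h_id).
\]

\begin{theorem}\label{thm:dilation}
For every $k\ge1$ and $\varepsilon>0$ there is $A=A(k,\varepsilon)$ with the following property. Let $N_j\to\infty$ be any sequence along which the limits $c(d)=\lim_jc_{N_j}(d)$ exist. Then
\[
\sum_{r\text{ prime}:\ |c(r)-c(1)|>\varepsilon}\frac1r\le A.
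\]
\end{theorem}

The obstruction is familiar. Multiplicativity turns a correlation at scale $N$ into one at scale $pN$, restricted to multiples of $p$. At a fixed scale, Tao's entropy decrement argument \cite{Tao16} removes this restriction for most $p$. However, the primes of size $X$ may be exceptional at scale $XN$ for every $X$. This is why the method gives results at almost all scales \cite{TT}, but not at a prescribed one.

We overcome this by compression. Only a certain predictable part of $\lambda$ contributes to correlations. We show that its values on the multiples of the primes $p\asymp X$, in a window of length about $X$, can be approximately reconstructed from far fewer than $X/\log X$ bits, by a rule that ignores the residues modulo these primes. Hoeffding's inequality then removes the divisibility conditions.

The compression starts from a modest saving, which comes from integers with many divisors of comparable size. The saving is then squared repeatedly, as in a tensor product of codes. Ordinary decoding would multiply the error by a constant at each squaring. Lemma~\ref{lem:pin} avoids this by averaging the error over a whole range of description lengths.

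Theorem~\ref{thm:dilation} has unconditional consequences. A \emph{Furstenberg system} of $\lambda$ is a weak* limit point of the ordinary empirical measures of its shift orbit. Write $e(t)=e^{2\pi it}$.

\begin{theorem}\label{thm:twist}
No Furstenberg system of $\lambda$ has an eigenvalue $e(\alpha)$ with $\alpha$ irrational. Moreover, for distinct $h_1,\dots,h_k$,
\[
\sum_{n\le N}e(n\alpha)\lambda(n+h_1)\cdots\lambda(n+h_k)=o(N)
\]
if $\alpha$ is irrational, and for every real $\alpha$ if $k=2$.
\end{theorem}

\begin{remark}
For logarithmic averages the first assertion is due to Frantzikinakis and Host \cite{FH}. The case $k=2$ with $\alpha$ rational has been announced in \cite{OAI}, where one also passes to a larger scale using divisors of comparable size. We claim no novelty for that case and do not use that preprint. Passing to larger scales is also central to Walsh's work \cite{Walsh}. Lemma~\ref{lem:pin} is a graded version of the pinning lemma of \cite{Mon,RT}, and the passage from primes to $W$-rough integers follows \cite{FHK,Tao17}.
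\end{remark}

Finally, we answer Question~\ref{q}.

\begin{theorem}\label{thm:sarnak}
Every minimal system with $\tdeg(X)<\infty$ is disjoint from the M\"obius function. In particular, this holds if the system is mean $r$-equicontinuous for some $r$, or if $h^*_{\rm top}(X)<\infty$.
\end{theorem}

\subsection*{The paper is organized as follows.}
Section~\ref{sec:prelim} sets up a measure space carrying translations and dilations. Section~\ref{sec:codes} constructs and amplifies the compression codes. Section~\ref{sec:dilation} proves Theorem~\ref{thm:dilation}, and Section~\ref{sec:app} derives the other three theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{The affine model}
The letters $\ell,p,q,r,u,v$ denote primes. For a finite set $\cP$ of primes and $z\in\widehat\Z=\prod_\ell\Z_\ell$, put
\[
\kappa_\cP:=\sum_{p\in\cP}\frac1p,\qquad N_\cP(z):=\#\{p\in\cP:p\mid z\},\qquad \chi_\cP:=N_\cP/\kappa_\cP .
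\]
Under Haar measure, $\chi_\cP$ has mean $1$ and variance at most $1/\kappa_\cP$.

Extend $\lambda$ multiplicatively to positive rationals, and by $1$ to the other rationals. Given $N_j\to\infty$, pass to a subsequence along which
\[
\frac1{N_j}\sum_{n\ge1}\delta_{(n/N_j,\;n,\;(\lambda(n+t))_{t\in\Q})}
\]
converges vaguely on $(0,\infty)\times\widehat\Z\times\{\pm1\}^\Q$. Adjoin an independent uniform coordinate $\theta\in[0,1)$. We obtain a space $(\Omega,\fm)$ with points $x=(s,z,\theta,y)$. The coordinates $s,z,\theta$ are independent, with Lebesgue and Haar laws.

Given a parameter $K\ge1$, define, for $h\in\Z$ and integers $d\ge1$,
\[
x+h:=\Bigl(s,\,z+h,\,\theta+\tfrac h{Ks}\bmod1,\,y(\cdot+h)\Bigr),\qquad
dx:=\bigl(ds,\,dz,\,\theta,\,\lambda(d)y(\cdot/d)\bigr).
\]
Write $d\mid x$ if $d\mid z$. Translations preserve $\fm$, and $d(x+h)=dx+dh$. By complete multiplicativity, $x\mapsto dx$ is a measure-preserving bijection of $\Omega$ onto $\{d\mid x\}$.

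Put $\langle F\rangle_L:=L^{-1}\int_{s\le L}F\,d\fm$. For a fixed $S\ge1$, let $\Omega_D:=\{s\le SD\}$ and $\E_DF:=\langle F\rangle_{SD}$, with associated probability $\PP_D$. For integers $d\ge P$,
\begin{equation}\label{eq:transport}
\E_{DP}\bigl[\one_{d\mid x}F(x/d)\bigr]=P^{-1}\,\E_D\bigl[\one_{s\le SDP/d}\,F\bigr].
\end{equation}

The \emph{window} of $x$ is $W(x):=\{x+h:0\le\theta+h/(Ks)<1\}$. The windows partition $\Omega$, and a window in $\Omega_D$ has at most $SKD+1$ points. The multiples of $d$ in a window, if there are any, form the image of a window under multiplication by $d$. By translation invariance,
\begin{equation}\label{eq:window}
\E_DF=\E_D\Bigl[\frac1{|W(x)|}\sum_{x'\in W(x)}F(x')\Bigr].
\end{equation}
Also $\E_D[1/|W|]\ll\log(2D)/D$. Let $\cK_Y$ be the $\sigma$-algebra generated by $s$, $\theta$ and the $z_\ell$ with $\ell\le Y$.

\subsection{The predictable part}
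Define $g:=\E[\,y(0)\mid s,z,(y(t))_{t\ne0}]$. Dilations respect this conditioning, so $g(dx)=\lambda(d)g(x)$.

\begin{lemma}\label{lem:pred}
For distinct integers $h_i$, the functions $\prod_iy(h_i)$ and $\prod_ig(x+h_i)$ have the same conditional expectation given $(s,z)$.
\end{lemma}

\begin{proof}
Let $F\subset\Q$ be finite. We claim that $g$ is measurable with respect to $s,z,(y(t))_{t\notin F}$. Let $\Delta(s,z)$ be the conditional mean square distance from $g$ to such functions. Given $L$ and $\varepsilon$, choose a bounded function $f$ of $s$, $z$ and $y|_{F_0}$, with $F_0\not\ni0$ finite, such that $\langle|g-f|^2\rangle_L<\varepsilon$.

If $v<u$ are large consecutive primes, then $(u/v)F_0$ misses $F$, and $g(x)=g(vx/u)$ when $u\mid x$. Hence
\[
\langle\one_{u\mid x}\Delta\rangle_L\le\langle\one_{v\mid x}|g-f|^2\rangle_L .
\]
Sum over $u$ in a long range and divide by $\sum1/u$. The variance bound for $\chi_\cP$ gives $\langle\Delta\rangle_L\le\varepsilon$, proving the claim.

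Now $g(x+h_i)$ is the conditional expectation of $y(h_i)$ given all other coordinates, and by the claim it does not depend on the $y(h_j)$. We may therefore replace the factors one at a time.
\end{proof}

\subsection{Random blocks of primes}
A \emph{random scale of spread $\Lambda$} is the integer part $P$ of $\exp\exp U$, where $U$ is uniform in an interval of length $\Lambda\ge1$ with large left endpoint.

\begin{lemma}\label{lem:block}
Let $P$ be a random scale of spread $\Lambda$, and let $\cP$ be the set of primes in $(cP,c'P]$. Suppose that always $1\le c\le P$ and $1+(\log P)^{-2}\le c'/c=O(1)$. Then $\E_P\chi_\cP$ has mean $1$ and variance $O(1/\Lambda)$.

Consequently, let $\cP_1,\dots,\cP_n$ be independent such blocks, taken from disjoint ranges above $Y$, with $n\le\Lambda$. Suppose that $w\ge0$ is $\cK_Y$-measurable, $\E_Dw\le1$, and neither $w$ nor $F$ depends on the blocks. Then the expectation over the blocks of $\E_D[wF\prod_i\chi_{\cP_i}]$ is
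\[
\E_D[wF]+O\bigl(\sqrt{n/\Lambda}\bigr)\,\E_D[wF^2]^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\E_P\chi_\cP=\sum_p\alpha_p\one_{p\mid z}$, so that $\sum\alpha_p/p=1$. The probability that $p\in\cP$ is $O(\log(c'/c)/(\Lambda\log p))$. In that event $\kappa_\cP\asymp\log(c'/c)/\log p$, by the prime number theorem with its classical error term. Thus $\alpha_p=O(1/\Lambda)$, and the variance is at most $\sum\alpha_p^2/p=O(1/\Lambda)$. The second assertion follows from independence and Cauchy--Schwarz.
\end{proof}

\subsection{Correlation sequences}
Let $T$ be an invertible probability-preserving transformation, and let $\mathcal C$ denote complex conjugation.

\begin{lemma}\label{lem:vdc}
Let $|f_i|\le1$, and let $V_d\in L^\infty$ vanish for $d\notin[1,L]$. For suitable integers $n=n(\iota,d,t)$,
\[
\Bigl|\frac1L\sum_d\int V_d\prod_{i=1}^kT^{h_id}f_i\Bigr|^{2^k}\ll_k\frac1{L^k}\sum_{t\in(-L,L)^k}\Bigl|\frac1L\sum_d\int\prod_{\iota\in\{0,1\}^k}\mathcal C^{|\iota|}T^nV_{d+\iota\cdot t}\Bigr|.
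\]
\end{lemma}

\begin{proof}
Compose the $d$-th term with $T^{-h_kd}$ and remove $f_k$ by Cauchy--Schwarz, writing the second copy of $d$ as $d+t_k$. For each $t_k$ this leaves an expression of the same form with $k-1$ functions. Conclude by induction and H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:primes}
For $k\ge1$ and $0<\delta<1$ there are $W$ and $L_0$ such that the following holds for $L\ge L_0$. For every sequence $\mathbf a(d)=\int\prod_{i=0}^kT^{h_id}f_i$ with $|f_i|\le1$, the averages of $\mathbf a$ over the primes in $(L,(1+\delta)L]$ and over the integers coprime to $W$ in that interval differ by at most $\delta$.
\end{lemma}

\begin{proof}
Let $W$ be the product of the primes up to a large bound. For $(j,W)=1$, put $\Lambda_j(d)=\frac{\varphi(W)}W\log(Wd+j)$ if $Wd+j$ is prime, and $\Lambda_j(d)=0$ otherwise. By Green, Tao and Ziegler \cite{GT,GTZ}, in the form of \cite[Theorem 2.2]{FHK}, the Gowers norm $\|\Lambda_j-1\|_{U^{k+2}[L]}$ is as small as we wish once $W$ and then $L$ are large. The sequence $d\mapsto\mathbf a(Wd+j)$ is again of the stated form. Apply Lemma~\ref{lem:vdc} with the constants $V_d=\Lambda_j(d)-1$ on two initial segments, subtract, and average over $j$.
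\end{proof}

\section{Compression codes}\label{sec:codes}

This section shows that the predictable part can be approximately recovered from a very sparse sample. Fix $S$, and fix $G$ obtained from $g$ by composing with an odd function with finitely many values in $[-1,1]$. Thus $G(dx)=\lambda(d)G(x)$. All objects depend on a parameter $b\to\infty$, to which $o(1)$ refers, and we take $K=b$. Implied constants may depend on $S$ and $G$.

A \emph{$Y$-sample} is a $\cK_Y$-measurable set $\Sigma\subset\Omega_D$. The \emph{observation} $Z_\Sigma(x)$ is the string of values of $y(0)$ and $G$ at the points of $\Sigma\cap W(x)$. A \emph{decoder} for $\Sigma$ is a function that takes values in the range of $G$ and is measurable with respect to $\cK_Y$ and $Z_\Sigma$. For a finite set $\cE$ of positive integers, put
\[
w_\cE:=\sum_{e\in\cE}\one_{e\mid x}\Big/\sum_{e\in\cE}\frac1e,\qquad\text{so that }w_\cE\le\max\cE .
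\]

\begin{definition}
A \emph{code} of \emph{size} $Y$ and \emph{saving} $a$ is a tuple $(D,\cE,w,\Sigma,\hat g)$ such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $\cE\subset[D,(2+o(1))D]$, all its prime factors are at most $Y$, and $SKD+1\le Y$;
\item $w$ depends only on the valuations of $z$ at primes $\ell\le Y$, and
\[
0\le w\le w_\cE,\qquad\E_Dw=1-o(1),\qquad\|w\|_\infty\PP_D(w>0)\le e^b;
\]
\item $\Sigma$ is a $Y$-sample with $\PP_D(\Sigma)\le e^{-a}\PP_D(w>0)$, and $\hat g$ is a decoder for it.
\end{enumerate}
Its \emph{error} is $\E_D[w\one_{\hat g\ne G}]$.
\end{definition}

\subsection{A first code}

\begin{proposition}\label{prop:first}
There is a code of size $\exp(e^b)$, saving $b^{6/5}$ and error $o(1)$.
\end{proposition}

\begin{proof}
Let $M\le\log b$ tend to infinity through factorials, and put $F=\{i/M:0<|i|\le M^2\}$. By the definition of $g$, there is a function $f$ of $s$, $(z_\ell)_{\ell\le M}$ and $y|_F$, with values in the range of $G$, such that $\PP_1(f\ne G)=o(1)$.

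\smallskip\noindent\emph{The weight.}
Put $\tau=b/3$ and $j=\lceil\exp(\tau^{1/4})\rceil$. Starting at $e^\tau$, take consecutive intervals of ratio $1+\tau^{-2}$ until $\exp(\tau e^\tau)$ is reached. Each contains at least $j$ primes, and the reciprocals of all these primes sum to $\tau+O(1)$. Consider the products $e'$ of $j$ distinct primes from every interval, with weights $1/e'$.

By averaging, there is $D'$ such that the set $\cE'$ of products in $[D',2D']$ is nonempty, and those within a factor $1+3/\tau$ of an endpoint carry a fraction $O(1/\tau)$ of its weight. Let $V'$ be the set of $z$ divisible by between $\Delta_-$ and $\Delta_+$ elements of $\cE'$, where
\[
\Delta_\pm:=(j+1)^{\tau\pm\tau^{2/3}}.
\]

Choose $e'\in\cE'$ according to the weights, and let $n\in\widehat\Z$ be Haar distributed. With probability $1-O(\tau^{-1/3})$, the number $i$ of our primes dividing $n$ is within $\tau^{2/3}$ of $\tau$, these primes lie in distinct intervals and do not divide $e'$, and $e'$ is not near an endpoint. In that event exactly $(j+1)^i$ elements of $\cE'$ divide $e'n$. Hence $e'n\in V'$ with probability $1-O(\tau^{-1/3})$.

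Put $D=MD'$, $\cE=M\cE'$ and $w=w_\cE\one_{V'}$. Then $\log D\le\exp(2\tau+o(\tau))$ and $\Delta_+/\Delta_-\le e^b$. So (i) and (ii) hold with $Y=\exp(e^b)$, and $\PP_D(w>0)=\PP_D(V')/M$.

\smallskip\noindent\emph{The decoder.}
Give the pairs $(x,e)$ with $e\in\cE$ and $e\mid x$ the probability obtained by sampling $x$ from $w_\cE\PP_D$ and then $e$ uniformly. Then $e$ has law proportional to $1/e$. Given $e$, the point $x/e$ has Haar distributed $z$-coordinate and density at most $2$ with respect to $\PP_1$.

Call $(x,e)$ \emph{usable} if all the points $x+te$, $t\in F$, lie in $W(x)\cap V'$. Call it \emph{correct} if $\lambda(e)f(x/e)=G(x)$. Since $M/K\to0$ and $|F|\tau^{-1/3}\to0$, a pair is usable and correct with probability $1-o(1)$. For fixed $x$, the sets $\{x+te:t\in F\}$ are disjoint, because a ratio of distinct elements of $\cE$ involves primes larger than $M^2$.

Take a prime $\ell_0\in(Y/2,Y]$. The points of a window have distinct residues modulo $\ell_0$. Select each residue independently with probability $\rho=\Delta_-^{-1/(2|F|)}$, and let $\Sigma$ consist of the points of $V'\cap\Omega_D$ with selected residue. Define $\hat g(x)$ by plurality vote among the values $\lambda(e)f(x/e)$, where $(x,e)$ is usable and all the $x+te$ lie in $\Sigma$.

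Different usable pairs vote independently, each with probability $\Delta_-^{-1/2}$. If $w(x)>0$ and at least half of the pairs at $x$ are usable, some pair votes with probability $1-o(1)$. The vote is then wrong with probability at most four times the fraction of incorrect pairs at $x$. So the expected error is $o(1)$. Fix a selection with error $o(1)$ and at most $2\rho\ell_0$ residues. The saving is at least $\log(1/(2M\rho))\gg\tau^{5/4}/\log^2b$, which suffices.
\end{proof}

\subsection{Decoding from a sparse set}
Fix a code. In a given window, and given $\cK_Y$, the \emph{codewords} are the outputs of the decoder on all possible observation strings. There are $\exp(O(|\Sigma\cap W|))$ of them. A \emph{codeword field} is a measurable function whose restriction to each window is a codeword; $\hat g$ is one.

Let $\cP_1,\dots,\cP_n$ be disjoint finite sets of primes larger than $Y$. Let $\pi$ be the probability that $z$ has a prime factor in each of them, and let $\zeta$ be the indicator of this event divided by $\pi$. For a set $B=\{s\le s_0\}\subset\Omega_D$, write
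\[
d(\psi,\psi'):=\E_D[\one_Bw\one_{\psi\ne\psi'}],\qquad d_\zeta(\psi,\psi'):=\E_D[\one_Bw\zeta\one_{\psi\ne\psi'}].
\]

\begin{lemma}\label{lem:sparse}
For any two codeword fields,
\[
d\le2d_\zeta+O(e^{b-a}/\pi)\qquad\text{and}\qquad d_\zeta\le2d+O(e^{b-a}/\pi).
\]
Consequently, let $\Phi$ be any measurable function. In each window let $\psi$ be the first codeword minimizing $\sum w\zeta\one_{\psi\ne\Phi}$. Then
\[
d(\psi,G)\le d(\hat g,G)+4d_\zeta(\hat g,G)+4d_\zeta(\Phi,G)+O(e^{b-a}/\pi).
\]
\end{lemma}

\begin{proof}
Condition on $\cK_Y$. Each prime $u>Y$ divides at most one point of the window, and different primes are independent. Hence the indicators $\pi\zeta(x)$, for $x$ in the window, are negatively associated \cite{JP}. For a subset $A$ of the window, put
\[
w(A)=\sum_{x\in A}\frac{w(x)}{\|w\|_\infty},\qquad X(A)=\sum_{x\in A}\frac{w(x)\pi\zeta(x)}{\|w\|_\infty}.
\]
Negative association gives $\E e^{-X(A)}\le e^{-\pi w(A)/2}$ and $\E e^{X(A)}\le e^{2\pi w(A)}$.

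Let $A$ range over the disagreement sets of pairs of codewords. By Jensen's inequality, the expected maxima of $\pi w(A)/2-X(A)$ and of $X(A)-2\pi w(A)$ are $O(|\Sigma\cap W|)$. Now use \eqref{eq:window} and $\|w\|_\infty\PP_D(\Sigma)\le e^{b-a}$. The last assertion follows from $d_\zeta(\psi,\hat g)\le2d_\zeta(\hat g,\Phi)$.
\end{proof}

\subsection{A graded pinning lemma}
Let $\cP$ be a finite index set. For $v\in\cP$, let $Z_v^0,\dots,Z_v^C$ be finite-valued random variables, each determining the next. Put $Z_v^c=Z_v^0$ for $c<0$, and let $Z_v^c$ be trivial for $c>C$. Let the $\xi_v$ be independent exponential variables of mean one, and put
\[
\cW_t:=\bigl(Z_v^{\lceil t-\xi_v\rceil}\bigr)_{v\in\cP}.
\]
Entropies involving $\cW_t$ are computed for fixed $(\xi_v)$ and then averaged.

\begin{lemma}\label{lem:pin}
Let $1\le L<C$ be an integer. There are numbers $j(u,v)\ge0$ with
\[
\sum_uj(u,v)\le\sum_{c=1}^Ce^{c-L}H(Z_v^c)
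\]
such that, for all $u,v$ and every random variable $\Gamma$ determined by $Z_u^0$,
\[
\int_0^{2C-L}H(\Gamma\mid\cW_t)\,dt\le\sum_{c=1}^C\bigl(H(\Gamma\mid Z_u^c)+H(\Gamma\mid Z_v^c)\bigr)+j(u,v).
\]
\end{lemma}

\begin{proof}
Let $\cW_t^{-u}$ be $\cW_t$ with the index $u$ omitted. For a random variable $Z$, put
\[
J_u(Z,\xi):=\sum_{c=0}^CI\bigl(Z;Z_u^c\mid Z_u^{c+1},\cW^{-u}_{c+\xi}\bigr).
\]
As $t$ decreases, $\cW_t$ acquires $Z_u^c$ at time $c+\xi_u$. The chain rule, averaged over $(\xi_v)$, therefore gives
\begin{equation}\label{eq:chain}
\sum_u\int_0^\infty e^{-\xi}J_u(Z,\xi)\,d\xi\le H(Z).
\end{equation}
Next, $I(\Gamma;A\mid B)\le I(Z;A\mid B)+I(\Gamma;A\mid B,Z)$. In the definition of $J_u$, the conditioning in the term $c-1$ determines both $Z_u^c$ and the conditioning in the term $c$. Hence
\begin{equation}\label{eq:switch}
J_u(\Gamma,\xi)\le J_u(Z,\xi)+H(\Gamma\mid Z).
\end{equation}

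Put $R=C-L$. For $0<t\le C+R$, let $c_0=\max(0,\lceil t-R\rceil)$. Since $\cW_t$ determines $Z_u^{\lceil t\rceil}$,
\[
H(\Gamma\mid\cW_t)\le H(\Gamma\mid Z_u^{c_0})+\sum_{c_0\le c<t}I\bigl(\Gamma;Z_u^c\mid Z_u^{c+1},\cW_t^{-u}\bigr).
\]
The first term vanishes when $c_0=0$, and in the sum $0<t-c\le R$. Integrating in $t$ gives the upper bound
\[
\sum_{c=1}^CH(\Gamma\mid Z_u^c)+\int_0^RJ_u(\Gamma,\xi)\,d\xi .
\]
Apply \eqref{eq:switch} with $Z=Z_v^{\lceil\xi\rceil+L}$, and put $j(u,v)=\int_0^RJ_u(Z_v^{\lceil\xi\rceil+L},\xi)\,d\xi$. The bound on $\sum_uj(u,v)$ follows from \eqref{eq:chain}.
\end{proof}

\subsection{Amplification}
Let $(D,\cE,w,\Sigma,\hat g)$ be a code of size $Y$, saving $a$ and error $o(1)$, with $b\le\log\log Y\le2b$. Let $n\to\infty$ satisfy
\[
n\le20b,\qquad n(b+n^5)=o(a).
\]
Define $Y_i$ by $\log\log Y_i=\log\log Y+i(n^4+2)$. Let $P_1,\dots,P_n$ be independent random scales of spread $n^4$, with $P_i$ drawn using the interval $[\log\log Y_{i-1}+1,\log\log Y_i-1]$. Put $\delta=n^{-2}$, and let $\cP_i$ be the set of primes in $(P_i,(1+\delta)P_i]$. Write $\kappa_i,N_i,\chi_i$ for the associated quantities. Then $\sum\kappa_i=o(1)$ and $\log(1/\kappa_i)=O(b+n^5)$.

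\begin{proposition}\label{prop:amp}
For each choice of the $P_i$ there is a code $(D^*,\cE^*,w^*,\Sigma^*,\hat g^*)$ of size $Y_n$ and saving $2^n$, with
\[
D^*=D\prod_iP_i,\qquad\cE^*=\cE\,\cP_1\cdots\cP_n,\qquad w^*=w\prod_i\kappa_i^{-1}\one_{N_i\ge1},
\]
whose expected error is $o(1)$.
\end{proposition}

\begin{proof}
Conditions (i) and (ii) are immediate. We may assume $a\le e^b$. Let $L$ be an integer of size $A_0(b+n^5)$, where $A_0$ is a large constant.

\smallskip\noindent\emph{Step 1: graded samples.}
Put
\[
D_i=D\prod_{j\le i}P_j,\qquad w_i=w\prod_{j\le i}2\kappa_j^{-2}\one_{N_j\ge2},\qquad V_i=\{w_i>0\}.
\]
Since $\kappa_j^2/3\le\PP(N_j\ge2)\le\kappa_j^2/2$, we have $\E w_i\le1$ and $\|w_i\|_\infty\PP(V_i)\le e^b$. Put $C_0=\lfloor a\rfloor$ and $C_{i+1}=2C_i-2L-1$. Then $C_n=(1-o(1))2^nC_0$.

At stage $i$ we construct $Y_i$-samples $\Sigma_0\supset\dots\supset\Sigma_{C_i}$ in $\Omega_{D_i}$, depending only on $P_1,\dots,P_i$, with
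\begin{equation}\label{eq:graded}
\Sigma_0\supset V_i\cap\Omega_{D_i},\qquad\PP_{D_i}(\Sigma_c)\le2e^{-c}\PP(V_i).
\end{equation}
Let $\mathcal L_c(x)$ be minus the logarithm of the conditional probability of the value $G(x)$, given $\cK_{Y_i}$ and $Z_{\Sigma_c}$. Put
\[
\varepsilon_i:=\frac1{C_i}\sum_{c=1}^{C_i}\E_{D_i}[w_i\mathcal L_c].
\]
Since $G$ has finite range, $\E_{D_i}[w_i\mathcal L_c^2]=O(1)$. At stage $0$, take $\Sigma_c=\Sigma$ for $c\ge1$ and $\Sigma_0=\Sigma\cup(V_0\cap\Omega_D)$. Fano's inequality gives $\varepsilon_0=o(1)$.

\smallskip\noindent\emph{Step 2: doubling.}
Suppose that stage $i$ is complete. Write $C=C_i$, and let $P,\cP,\kappa,\chi$ refer to the index $i+1$. Put $\Sigma_c=\Sigma_0$ for $c<0$ and $\Sigma_c=\emptyset$ for $c>C$. With $(\xi_v)$ as in Lemma~\ref{lem:pin}, define
\[
\Sigma'_t:=\Omega_{D_{i+1}}\cap\bigcup_{v\in\cP}v\,\Sigma_{\lceil t-\xi_v\rceil}.
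\]
The probability that $\lceil t-\xi_v\rceil\le c$ is at most $e^{c-t}$, and $|\cP|/P\le(1+\delta)\kappa$. By \eqref{eq:transport} and \eqref{eq:graded},
\begin{equation}\label{eq:cost}
\E_\xi\,\PP_{D_{i+1}}(\Sigma'_t)\ll\kappa Ce^{-t}\PP(V_i)\ll\kappa^{-1}Ce^{-t}\PP(V_{i+1}).
\end{equation}

Condition on $\cK_{Y_{i+1}}$ and consider a window in $\Omega_{D_{i+1}}$. Let $Z_v^c$ be the observation at its points in $v\Sigma_c$, so that $\cW_t$ is the observation of $\Sigma'_t$. If $x\in V_i$ and $uv\mid x$, with $u\ne v$ in $\cP$, then $G(x)$ is determined by $Z_u^0$. Apply Lemma~\ref{lem:pin} with $\Gamma=G(x)$. Multiply by $\kappa^{-2}w_i(x)$ and sum over all such triples $(x,u,v)$. The total weight given to $x$ is at least $w_{i+1}(x)$. Then average over windows by \eqref{eq:window}.

The window has fewer than $uv$ points, so each pair $(u,v)$ occurs for at most one $x$. Moreover $H(Z_v^c)\ll|v\Sigma_c\cap W|$. Hence the terms $j(u,v)$ contribute
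\[
\ll\kappa^{-2}\|w_i\|_\infty\sum_{c=1}^Ce^{c-L}\kappa\,\PP_{D_i}(\Sigma_c)\ll\kappa^{-1}Ce^{b-L},
\]
which is at most $\delta C$ if $A_0$ is large.

For the other terms, $H(G(x)\mid Z_v^c)$ is at most the conditional expectation of $\mathcal L_c(x/v)$, by Gibbs' inequality. Also $w_i(x)=w_i(x/v)$, and the number of choices of $u$ is at most $N_\cP(x/v)$. By \eqref{eq:transport} these terms contribute at most
\[
2(1+\delta)\sum_{c=1}^C\E_{D_i}[w_i\chi\mathcal L_c].
\]
By Lemma~\ref{lem:block}, the expectation of this over $P$ is at most $2(1+\delta)C(\varepsilon_i+O(\delta))$.

For each $P$, use Markov's inequality to fix $(\xi_v)$ with two properties. The weighted entropy integral is at most $1+\delta$ times its mean, and $\sum_{t=1}^{2C}e^t\PP_{D_{i+1}}(\Sigma'_t)$ is at most $3/\delta$ times its mean. Take $\Sigma'_{c+L}$ as the new sample of level $c$, for $1\le c\le C_{i+1}$. The new sample of level $0$ is the union of the sample of level $1$ and $V_{i+1}\cap\Omega_{D_{i+1}}$.

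Since $\log(C^2/\kappa\delta)=O(b+n^5)$, the estimate \eqref{eq:cost} gives \eqref{eq:graded} at stage $i+1$. The entropy given $\cW_t$ is nondecreasing in $t$, so the sum over the new levels is at most the integral. We obtain
\[
\E_P\,\varepsilon_{i+1}\le\frac{2C_i}{C_{i+1}}(1+\delta)^2\bigl(\varepsilon_i+O(\delta)\bigr).
\]
As $n\delta\to0$ and $\prod_i2C_i/C_{i+1}\to1$, the expectation of $\varepsilon_n$ is $o(1)$.

Let $\Sigma^*$ be the final sample of level $\lceil C_n/2\rceil$. It satisfies (iii) with saving $2^n$. Let $\Phi$ be the most likely value of $G$ given $\cK_{Y_n}$ and $Z_{\Sigma^*}$. Its error probability is at most the conditional entropy, so
\begin{equation}\label{eq:twoprime}
\E_{D^*}[w_n\one_{\Phi\ne G}]\le2\varepsilon_n .
\end{equation}

\smallskip\noindent\emph{Step 3: removing the second prime.}
Let $d=v_1\cdots v_n$ with $v_i\in\cP_i$. Apply Lemma~\ref{lem:sparse} to the original code, the set $B=\{x:dx\in\Omega_{D^*}\}$, the sets $\cP_i\setminus\{v_i\}$ and the function $\Phi_d(x)=\lambda(d)\Phi(dx)$. Let $\psi_d$ be the resulting codeword field. For $x\in\Omega_{D^*}$ with $w^*(x)>0$, take the least such $d$ dividing $x$ and put $\hat g^*(x)=\lambda(d)\psi_d(x/d)$. Extend $\hat g^*$ by a constant. This is a decoder for $\Sigma^*$, and by \eqref{eq:transport} its error is $\ll\avg_dd(\psi_d,G)$.

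We bound the terms in Lemma~\ref{lem:sparse}. Here $\pi=(1-o(1))\prod\kappa_i$, so $e^{b-a}/\pi=o(1)$. Since $\zeta\ll\prod\chi_i$, Lemma~\ref{lem:block} shows that $d_\zeta(\hat g,G)$ is $o(1)$ in expectation. Finally, by \eqref{eq:transport},
\[
\avg_dd_\zeta(\Phi_d,G)\ll\E_{D^*}\Bigl[w\,\one_{\Phi\ne G}\prod_i\kappa_i^{-2}N_i\one_{N_i\ge2}\Bigr]\le\E_{D^*}[w_n\one_{\Phi\ne G}]+O\Bigl(\sum_i\kappa_i\Bigr).
\]
By \eqref{eq:twoprime}, this is $o(1)$ in expectation.
\end{proof}

\section{The dilation identity}\label{sec:dilation}

We now use the codes to remove the divisibility conditions. Fix $m,h_0,\dots,h_k$. For $\phi:\Omega\to[-1,1]$, put
\[
C_\phi(L,d):=\Bigl\langle\one_{m\mid z+h_0d}\prod_{i=1}^k\phi(x+h_id)\Bigr\rangle_L .
\]
We write $C_y$ for the case $\phi=y(0)$. Thus $c(d)=C_y(d,d)=C_g(d,d)$, by Lemma~\ref{lem:pred}. Replacing $L$ by $(1+\delta)L$ changes $C_\phi$ by $O(\delta)$.

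\subsection{Removing divisibility}

\begin{lemma}\label{lem:hoeff}
Let $\cP$ be a set of $\gg X/\log X$ primes in $(X,O(X)]$, and let $\Sigma\subset\Omega_{DX}$ be an $X$-sample. For $p\in\cP$, let $|F_p|\le B$ be measurable with respect to $Z_\Sigma$, $s$, $\theta$ and $(z_\ell)_{\ell\notin\cP}$. Then
\[
\avg_{p\in\cP}\bigl|\E_{DX}[(p\one_{p\mid x}-1)F_p]\bigr|\ll BKD\log(DX)\Bigl(\PP_{DX}(\Sigma)+\frac{\log(DX)}X\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Absorb signs into the $F_p$. Condition on $s$, $\theta$ and $(z_\ell)_{\ell\notin\cP}$, and substitute a fixed string for $Z_\Sigma$. The sums $\sum_{x\in W}(p\one_{p\mid x}-1)F_p(x)$ are then independent, of mean zero, and $O(BKDX)$. By Hoeffding's inequality, the expected maximum of their sum over all strings is
\[
\ll BKDX\sqrt{|\cP|(1+|\Sigma\cap W|)}.
\]
Now apply \eqref{eq:window}, Cauchy--Schwarz, and $\E_{DX}[1/|W|]\ll\log(DX)/X$.
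\end{proof}

\begin{proposition}\label{prop:model}
Let $R\ge2$ and $\eta>0$. There are arbitrarily large $X$ for which, with a suitable $K$, some $\phi:\Omega\to[-1,1]$ satisfies
\[
\avg_{X<p\le2RX}\bigl|c(d)-(-1)^kC_\phi(dp,dp)\bigr|\le\eta\qquad(1\le d\le R).
\]
\end{proposition}

\begin{proof}
Take $S=6R^2$ and $|G-g|\le\eta/(2k)$. Implied constants may now depend on $R$ and the $h_i$.

\smallskip\noindent\emph{Step 1: two amplifications.}
Apply Proposition~\ref{prop:amp} to the code of Proposition~\ref{prop:first} with $n=\lfloor b^{1/100}\rfloor$, and fix a good choice of blocks. We obtain a code $(D,\cE,w,\Sigma,\hat g)$ of size $Y\le\exp(e^{2b})$, saving $a=2^{\lfloor b^{1/100}\rfloor}$ and error $o(1)$.

Apply Proposition~\ref{prop:amp} to this code with $n=\lceil10b\rceil$, now keeping $P_1,\dots,P_n$ random. This gives $(D^*,\cE^*,w^*,\Sigma^*,\hat g^*)$ of size $Y_n$. Let $Q$ be an independent random scale of spread $b$, whose interval starts at $\log\log Y_n+1$. Put $X=Q\prod P_i$, so that $DX=D^*Q$. Let $\cQ$, $\cP$, $\cP'$ be the sets of primes in
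\[
(Q,2Q],\qquad(X,2RX],\qquad(2RX,4RX].
\]
The set $\Sigma^\dagger=\Omega_{DX}\cap\bigcup_{q\in\cQ}q\Sigma^*$ is a $2Q$-sample, and $\PP_{DX}(\Sigma^\dagger)\le\exp(-2^n)$. Since $\log Y\le e^{2b}$ and $\log\log X\asymp b^5$,
\begin{equation}\label{eq:budget}
(Y\log X)^{O(1)}\bigl(\PP_{DX}(\Sigma^\dagger)+1/X\bigr)=o(1).
\end{equation}
So the bound in Lemma~\ref{lem:hoeff} is $o(1)$ whenever $B\le(Y\log X)^{O(1)}$.

\smallskip\noindent\emph{Step 2: decoding along multiples of $p$.}
If $x\in\Omega_{DX}$ has a prime factor in $\cQ$, let $q$ be the least one and put $\Phi(x)=-\hat g^*(x/q)$. Otherwise put $\Phi(x)=0$.

For $p\in\cP\cup\cP'$, apply Lemma~\ref{lem:sparse} to the code $(D,\cE,w,\Sigma,\hat g)$, the set $B=\{x:px\in\Omega_{DX}\}$, the sets $\cP_1,\dots,\cP_n,\cQ$ and the function $\Phi_p(x)=-\Phi(px)$. Call the resulting codeword field $\tilde\psi_p$.

Here $\log(1/\pi)=O(b^6)$, so $e^{b-a}/\pi=o(1)$. By Lemma~\ref{lem:block}, $d_\zeta(\hat g,G)=o(1)$ in expectation. Two applications of \eqref{eq:transport} give
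\[
\avg_pd_\zeta(\Phi_p,G)\ll\E_{DX}\bigl[\chi_{\cP\cup\cP'}\,w^*\kappa_\cQ^{-1}\one_{N_\cQ\ge1}\one_{\Phi\ne G}\bigr]\ll\E_{D^*}\bigl[\chi_{\cP\cup\cP'}\,w^*\one_{\hat g^*\ne G}\bigr].
\]
The starred code does not depend on $Q$. Averaging over $Q$ by Lemma~\ref{lem:block}, and then over the $P_i$, shows that this is $o(1)$ in expectation. Hence $\avg_pd(\tilde\psi_p,G)=o(1)$ in expectation.

Apply Lemma~\ref{lem:sparse} again, to the pair $\tilde\psi_p,\hat g$, using the single set $\cP'$ if $p\in\cP$ and the single set $\cP$ if $p\in\cP'$. For these sets the function $\zeta$ differs from $\chi_{\cP'}$ or $\chi_\cP$ by $o(1)$ in $L^1(w\PP_D)$, and $d_\zeta(\hat g,G)=o(1)$ in expectation by Lemma~\ref{lem:block}. So $\avg_pd_\zeta(\tilde\psi_p,G)=o(1)$ in expectation as well.

Put $\psi_p(x)=-\tilde\psi_p(x/p)$ for $p\mid x$, and $\Delta_p=w\one_{p\mid x}\one_{\psi_p\ne G}$. By the above, we can fix $P_1,\dots,P_n,Q$ so that
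\begin{equation}\label{eq:real}
\sum_{p\in\cP}\E_{DX}[\Delta_p(1+\chi_{\cP'})]=o(\kappa_\cP),\qquad\sum_{p\in\cP'}\E_{DX}[\Delta_p\chi_\cP]=o(\kappa_{\cP'}).
\end{equation}

The rule producing $\psi_p(x)$ reads only $s$, $\theta$, the coordinates $z_\ell/p$ for $\ell\le2Q$, and the values of $\Phi$ at the points $x+hp$ of $W(x)$. This rule makes sense whether or not $p\mid x$. We use it to extend $\psi_p$ to all of $\Omega_{DX}$. Then $\psi_p$ is a decoder for the $2Q$-sample $\Sigma^\dagger$.

\smallskip\noindent\emph{Step 3: one function for all $p$.}
Let $p(x)$ be the least prime factor of $x$ in $\cP$, when there is one. For $p'\in\cP'$, put
\[
F_{p'}:=\kappa_\cP^{-1}w\,\one_{N_\cP\ge1}\one_{\psi_{p(x)}\ne\psi_{p'}}.
\]
By \eqref{eq:real}, $\avg_{p'}\E_{DX}[p'\one_{p'\mid x}F_{p'}]=o(1)$. The functions $F_{p'}$ do not involve $z_\ell$ for $\ell\in\cP'$. Lemma~\ref{lem:hoeff} and \eqref{eq:budget} therefore give some $p'$ with $\E_{DX}F_{p'}=o(1)$.

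Put $\psi=\psi_{p'}$. Using \eqref{eq:real} once more, we get $\E_{DX}[w\chi_\cP\one_{\psi\ne G}]=o(1)$. By (ii), the same holds with $w_\cE$ in place of $w$. Hence some $e\in\cE$ satisfies
\[
\E_{DX}[e\one_{e\mid x}\chi_\cP\one_{\psi\ne G}]=o(1).
\]
Define $\phi(x)=\lambda(e)\psi(ex)$ for $s\le2R^2X$, and $\phi(x)=0$ otherwise. Since $e\le3D$, this is well defined, and
\begin{equation}\label{eq:close}
\avg_{p\in\cP}\bigl\langle\one_{\phi(px)\ne-G(x)}\bigr\rangle_R=o(1).
\end{equation}

\smallskip\noindent\emph{Step 4: conclusion.}
By \eqref{eq:close} and translation invariance, $C_G(d,d)$ differs by $o(1)$, on average over $p\in\cP$, from
\[
(-1)^k\Bigl\langle p\one_{p\mid x}\one_{m\mid z+h_0dp}\prod_i\phi(x+h_idp)\Bigr\rangle_{dp}.
\]
Since $K\to\infty$, all the points $x+h_idp$ lie in $W(x)$ except on a set of relative measure $o(1)$. This set depends only on $(s,\theta)$, so discarding it costs $o(1)$ with or without the factor $p\one_{p\mid x}$.

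After multiplication by $e$, the remaining average has the form $\E_{DX}[p\one_{p\mid x}F_p]$, with $F_p$ as in Lemma~\ref{lem:hoeff} and $B=O(Y)$. By \eqref{eq:budget} we may drop the factor $p\one_{p\mid x}$, with average error $o(1)$. What is left is $(-1)^kC_\phi(dp,dp)+o(1)$. Finally, $|c(d)-C_G(d,d)|\le\eta/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dilation}}
Let $\delta$ be a small constant multiple of $\varepsilon$, and take $W=W(k,\delta)$ from Lemma~\ref{lem:primes}. Fix $R$. Apply Proposition~\ref{prop:model} with $\eta$ sufficiently small in terms of $R$ and $\delta$, and with $X$ large. Put $L=RX$ and
\[
\mathcal D=\{d\in(L,(1+\delta)L]:(d,W)=1\}.
\]
Let $r$ be $1$ or a prime $r\le R$ not dividing $W$. The primes in $(L/r,(1+\delta)L/r]$ form a proportion $\gg\delta/R^2$ of those in $(X,2RX]$. Averaging over them and using Lemma~\ref{lem:primes},
\[
(-1)^kc(r)=\avg_pC_\phi(L,rp)+O(\delta)=\avg_{d\in\mathcal D,\ r\mid d}C_\phi(L,d)+O(\delta).
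\]
As $X\to\infty$, the functions $(r\one_{r\mid d}-1)/\sqrt{r-1}$, for primes $r\le R$ not dividing $W$, are asymptotically orthonormal on $\mathcal D$. Bessel's inequality gives
\[
\sum_r\frac1r\Bigl|\avg_{d\in\mathcal D,\ r\mid d}C_\phi(L,d)-\avg_{d\in\mathcal D}C_\phi(L,d)\Bigr|^2\le2 .
\]
So the primes $r\le R$ with $|c(r)-c(1)|>\varepsilon$ have reciprocal sum at most $\sum_{r\mid W}1/r+O(\delta^{-2})$. This bound depends only on $k$ and $\varepsilon$, and $R$ is arbitrary.\qed

\section{Applications}\label{sec:app}

\subsection{Control at large scales}
Let $k\ge2$. For nonzero integers $m_2,\dots,m_k$ and $H\ge1$, define $U_H(R)\ge0$ by
\[
U_H(R)^{2^{k-1}}:=\avg_{t^0,t^1\in[H]^{k-1}}\Bigl\langle\prod_{\iota\in\{0,1\}^{k-1}}y\Bigl(\sum_{j=2}^km_jt_j^{\iota_j}\Bigr)\Bigr\rangle_R .
\]

\begin{lemma}\label{lem:control}
For every $\varepsilon>0$ there are $m_2,\dots,m_k$ such that, for each $H$, one has $|c(1)|\le\varepsilon+U_H(R)$ for all $R\ge1$ outside a set of logarithmic density zero.
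\end{lemma}

\begin{proof}
Let $\delta$ be a small multiple of $\varepsilon$. Call $R$ \emph{bad} if $|c(r)-c(1)|>\delta$ for more than a fraction $\delta$ of the primes $r\in(R,(1+\delta)R]$. By Theorem~\ref{thm:dilation}, the integral of $1/(R\log R)$ over the large bad $R$ converges. So the bad set has logarithmic density zero. For other large $R$, Lemma~\ref{lem:primes} gives
\[
c(1)=\avg_{R<d\le(1+\delta)R,\ (d,W)=1}C_y(R,d)+O(\delta).
\]
For $t\in[H]^{k-1}$, replace $(x,d)$ by $(x-mW\sum_jh_jt_j,\ d+mW\sum_jt_j)$, and average over $t$. This changes the right side by $O_{m,W,\delta}(H/R)$. The periodic factor is unchanged, and for $j\ge2$ the $j$-th factor does not depend on $t_j$. The Gowers--Cauchy--Schwarz inequality bounds the average by $U_H(R)$, with $m_j=mW(h_1-h_j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:equiv}}
It remains to show that (C$_{\log}$) implies (C). Multiplying $a_in+b_i$ by $\prod_{j\ne i}a_j$ reduces (C) to the statement that $c(1)=0$ for all $m$, $h_i$ and $(N_j)$. For $k=1$ this is the prime number theorem in progressions, so let $k\ge2$.

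Let $n_1,\dots,n_l$ be distinct integers. Then
\[
\int_1^Z\Bigl\langle\prod_iy(n_i)\Bigr\rangle_R\frac{dR}R=\lim_j\sum_{N_j\le n\le ZN_j}\frac{\prod_i\lambda(n+n_i)}n+O(1).
\]
By (C$_{\log}$) and a diagonal argument, this is $o(\log Z)$ as $Z\to\infty$.

The $2^{k-1}$ shifts in the definition of $U_H$ are distinct for all but a fraction $O_k(1/H)$ of the pairs $(t^0,t^1)$. Hence the upper logarithmic average of $U_H(R)^{2^{k-1}}$ is $O_k(1/H)$. Lemma~\ref{lem:control} gives $|c(1)|\le\varepsilon+O_k(H^{-2^{1-k}})$. Let $H\to\infty$ and then $\varepsilon\to0$.\qed

\subsection{Proof of Theorem~\ref{thm:twist}}
Let $\alpha$ be irrational. Every Furstenberg system is the law of $y|_\Z$ under $\langle\cdot\rangle_1$, for some choice of $(N_j)$. Write $T$ for translation by $1$. Given distinct $h_1,\dots,h_k$, put
\[
F_d=\prod_iy(h_id),\qquad u_d=\lim_{J\to\infty}\avg_{j\le J}e(-j\alpha)T^{dj}F_d,\qquad\mu_d=\langle|u_d|^2\rangle_d .
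\]
Then $|u_d|\le1$ and $T^du_d=e(\alpha)u_d$. The products $F_1$ and the constants span a dense subspace of $L^2$ of the Furstenberg system, so it suffices to prove that $\mu_1=0$.

Suppose that $\mu_1>0$. We have
\[
\mu_d=\lim_{J\to\infty}\avg_{j\le J}e(-j\alpha)\langle F_d\,T^{dj}F_d\rangle_d .
\]
For large $j$, the inner term is a correlation $c(d)$ with $2k$ distinct shifts. The bound in Theorem~\ref{thm:dilation} does not depend on $j$. Averaging it over $j$ and using Fatou's lemma, we find that $\mu_r\ge\mu_1/2$ for all primes $r$ outside a set with finite reciprocal sum.

So there are arbitrarily large $R$ such that this holds for at least half of the primes in $(R/2,R]$. For these primes, $\langle\bar u_rF_r\rangle_R=\langle|u_r|^2\rangle_R\ge\mu_1/4$. Apply Lemma~\ref{lem:vdc} on $\{s\le R\}$, with $V_r=\bar u_r$ for these primes and $V_d=0$ otherwise. The left side is $\gg(\mu_1/\log R)^{2^k}$.

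On the right side, suppose that the numbers $d_\iota=d+\iota\cdot t$ are distinct primes, with product $\Pi$. The integrand is then an eigenfunction of $T^\Pi$ with eigenvalue $e(\alpha\sum_\iota\pm\Pi/d_\iota)$. The integer $\sum_\iota\pm\Pi/d_\iota$ is not divisible by $d$, so it is nonzero, and the integral vanishes. Only $O(R^k)$ tuples $(d,t)$ have a repeated $d_\iota$. So the right side is $O(1/R)$, a contradiction.

Thus $\mu_1=0$. The stated estimate for irrational $\alpha$ follows by averaging over short intervals first.

For $k=2$ and rational $\alpha$, it suffices to show that $c(1)=0$ for every $m$ and $h_0$. Here
\[
U_H(R)^2=\lim_j\avg_{n\le RN_j}\Bigl|\avg_{t\le H}\lambda(n+m_2t)\Bigr|^2 .
\]
Matom\"aki, Radziwi\l\l\ and Tao \cite[Theorem 1.3]{MRT} proved that
\[
\sup_\beta\int_0^X\Bigl|\sum_{x\le n\le x+H}\lambda(n)e(\beta n)\Bigr|dx=o(HX)\qquad(H\le X,\ H\to\infty).
\]
Detecting residue classes modulo $m_2$ by characters, we see that $U_H(R)\to0$ as $H\to\infty$, uniformly in $R$. Lemma~\ref{lem:control} completes the proof.\qed

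\subsection{Proof of Theorem~\ref{thm:sarnak}}
The M\"obius function is $\boldsymbol\mu=\lambda\boldsymbol\mu^2$, and $\boldsymbol\mu^2$ is a limit in upper density of periodic functions. By Theorem~\ref{thm:twist},
\begin{equation}\label{eq:mobius}
\sum_{n\le N}\boldsymbol\mu(n+h)\boldsymbol\mu(n+h')e(n\alpha)=o(N)\qquad(h\ne h',\ \alpha\in\mathbb R).
\end{equation}

Let $d=\tdeg(X)<\infty$ and $x\in X$. Let $\varrho$ be a limit point of the empirical measures of $(T^nx,(\boldsymbol\mu(n+h))_{h\in\Z})$ on $X\times\{-1,0,1\}^\Z$. Write $\xi_h$ for the coordinates of the second factor and $\nu$ for the marginal on $X$. Put $u=\E_\varrho[\xi_0\mid X]$, so that $u\circ T^h=\E_\varrho[\xi_h\mid X]$. It suffices to show that $u=0$.

The factor $X_{\rm eq}$ is a rotation of a compact abelian group. Along the orbit of $x$, its characters are constant multiples of sequences $e(n\alpha)$. Disintegrate $\varrho$ and $\nu$ over $X_{\rm eq}$. By \eqref{eq:mobius}, for almost every $\zeta\in X_{\rm eq}$ the functions $\xi_h$ are pairwise orthogonal in $L^2(\varrho_\zeta)$, with norms at most $1$.

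Their projections onto the subspace $L^2(\nu_\zeta)$ are the functions $u\circ T^h$, and this subspace has dimension at most $d$. Applying Bessel's inequality to an orthonormal basis of it gives
\[
\sum_{h\in\Z}\|u\circ T^h\|_{L^2(\nu_\zeta)}^2\le d .
\]
Integrating over $\zeta$, we get $\sum_{h\in\Z}\|u\|_{L^2(\nu)}^2\le d$. Hence $u=0$. The two special cases follow from the results of \cite{Liu} quoted in the introduction.\qed

\begin{thebibliography}{99}
\bibitem{DG} T. Downarowicz and E. Glasner, \emph{Isomorphic extensions and applications}, Topol. Methods Nonlinear Anal. 48 (2016).
\bibitem{FH} N. Frantzikinakis and B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).
\bibitem{FHK} N. Frantzikinakis, B. Host and B. Kra, \emph{The polynomial multidimensional Szemer\'edi theorem along shifted primes}, Israel J. Math. 194 (2013).
\bibitem{GKL} A. Gomilko, D. Kwietniak and M. Lema\'nczyk, \emph{Sarnak's conjecture implies the Chowla conjecture along a subsequence}, Lecture Notes in Math. 2213 (2018).
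\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010); \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{HLSY} W. Huang, Z. Lian, S. Shao and X. Ye, \emph{Minimal systems with finitely many ergodic measures}, J. Funct. Anal. 280 (2021).
\bibitem{JP} K. Joag-Dev and F. Proschan, \emph{Negative association of random variables, with applications}, Ann. Statist. 11 (1983).
\bibitem{Liu} C. Liu, \emph{Conditional topomorphic degree and multivariate mean equicontinuity for minimal amenable group actions}, arXiv:2607.27400.
\bibitem{MRT} K. Matom\"aki, M. Radziwi\l\l\ and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).
\bibitem{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. 19 (2008).
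\bibitem{OAI} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint (2026).
\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012).
\bibitem{Tao16} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{Tao17} T. Tao, \emph{Equivalence of the logarithmically averaged Chowla and Sarnak conjectures}, in: Number Theory -- Diophantine Problems, Uniform Distribution and Applications, Springer (2017).
\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{The structure of correlations of multiplicative functions at almost all scales, with applications to the Chowla and Elliott conjectures}, Algebra Number Theory 13 (2019).
\bibitem{Walsh} M. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, Invent. Math. (2025).
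\end{thebibliography}

\end{document}
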